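\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}
\usepackage{hyperref}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Focusing supercritical radial NLS]{Blowup of the critical norm for the radial focusing energy-supercritical NLS in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a radial solution to the focusing energy-supercritical NLS with localized data cannot blow up in finite time while its critical Sobolev norm stays bounded. There is no restriction on the size of the solution. The result covers every critical regularity $1<s<2$ in dimensions $d\geq 12$, and part of this range for $d=9,10,11$. The proof compares the mass and the energy radiated by a concentrating solution, and needs no rigidity theorem for soliton-like solutions.
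\end{abstract}
\maketitle

\section{Introduction}
This paper concerns singularities of the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\begin{cases}
(i\partial_t+\Delta) u = -|u|^\alpha u, \\
u(0)=u_0\in H^2(\R^d).
\end{cases}
\end{equation}
The conserved \emph{mass} and \emph{energy} are
\[
M(u)=\int_{\R^d}|u|^2\,dx,\qquad E(u)=\int_{\R^d}\tfrac12|\nabla u|^2-\tfrac1{\alpha+2}|u|^{\alpha+2}\,dx.
\]
The symmetry $u(t,x)\mapsto\lambda^{2/\alpha}u(\lambda^2t,\lambda x)$ fixes the \emph{critical norm} $\dot H^s$, where
\[
s:=\tfrac d2-\tfrac2\alpha .
\]
We take $1<s<2$. The equation is then \emph{energy-supercritical}, but it has a unique solution $u\in C_tH_x^2\cap C^1_tL^2_x$ on a maximal interval $[0,T)$. If $T<\infty$, we say that $u$ \emph{blows up}. By the virial identity, this happens for all data of finite variance and negative energy.

A question going back to Cazenave and Weissler \cite{CW} is whether blowup forces the critical norm to be unbounded. Merle and Rapha\"el \cite{MR} proved that it does for radial solutions when $0<s<1$. Their argument relies on the conserved energy being subcritical. For $s>1$, Killip and Visan \cite{KV} treated the defocusing equation in dimensions $d\geq5$, where Morawetz estimates exclude soliton-like solutions. For the focusing equation with $s>1$, examples of blowup are constructed in \cite{MRR, Li}, and in \cite{MRR} the critical norm diverges only logarithmically. We know of no published result that applies to general large solutions in this case. Analogous theorems are known for the Navier--Stokes equations \cite{ESS} and for the radial focusing supercritical wave equation \cite{DKM}.

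Our main result is the following.

\begin{theorem}\label{T} Let $1<s<2$ and $d>4s+4$. Suppose $u_0\in H^2(\R^d)$ is radial and $|x|^4u_0\in L^2$. If the solution to \eqref{nls} blows up at time $T<\infty$, then
\[
\limsup_{t\to T}\|u(t)\|_{\dot H^s}=\infty .
\]
\end{theorem}

For $d\geq12$ this covers all powers $\frac4{d-2}<\alpha<\frac4{d-4}$. We will prove a stronger statement, involving the norm $\|f\|_{\dot B^s_{2,\infty}}=\sup_N N^s\|P_Nf\|_{L^2}$, where $P_N$ are the Littlewood--Paley projections.

\begin{theorem}\label{T2} Under the hypotheses of Theorem~\ref{T}, suppose $T<\infty$ and
\begin{equation}\label{bound}
\sup_{0\leq t<T}\|u(t)\|_{\dot B^s_{2,\infty}}<\infty .
\end{equation}
Then $u(t)$ converges in $L^2$ as $t\to T$, and the limit $u^*$ satisfies
\[
\limsup_{N\to\infty}N^s\|P_Nu^*\|_{L^2}>0.
\]
\end{theorem}

Theorem~\ref{T} follows by Fatou's lemma. So does the same statement for $\dot B^s_{2,q}$ with any $q<\infty$.

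Our starting point is the proof by Dodson and Murphy \cite{DM} of scattering below the ground state for the 3d radial cubic NLS. They combine the radial Sobolev embedding, a truncated virial identity, and Tao's splitting of the Duhamel integral into the recent and the distant past \cite{Tao}. We use the same three tools. For large solutions, however, the virial identity is not coercive, and we cannot exclude soliton-like solutions. We show instead that no such object can shrink to a point.

The reason is as follows. A bubble at scale $\lambda$ has mass about $\lambda^{2s}$. By the virial identity it has positive energy, about $\lambda^{2s-2}$. As $s>1$, it must radiate this energy in order to shrink. If $u^*\in\dot H^s$, it cannot do so at frequencies $\gtrsim1/\lambda$. Radiating the same energy at frequencies $\ll1/\lambda$ costs much more mass than the bubble has, and in high dimensions it cannot draw this mass from its surroundings. The main difficulty is that the bubble may live for an arbitrarily long time compared with $\lambda^2$. We therefore need flux estimates whose errors are summable over dyadic time intervals.

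\begin{remark} The theorem falls short of the full conjecture that a bounded critical norm implies scattering. We prove only global existence, and only for radial solutions in high dimensions. In particular, we obtain nothing new for the 3d cubic equation. The condition $d>4s+4$ enters through \eqref{exponents} and is probably not optimal.
\end{remark}

\begin{remark} The decay of $u_0$ is used only in Lemma~\ref{radiation}. It prevents rough waves from arriving from spatial infinity at the blowup time.
\end{remark}

\section{Preliminaries}
The notation $A\lesssim B$ means $A\leq CB$. The constant may depend on $d$, $\alpha$, and the fixed solution $u$, but never on a rescaling of $u$. Further dependence is shown by subscripts. For a function $f(t,r)$ we set
\[
\|f(r)\|:=\|f(\cdot,r)\|_{L_t^2(\R)},\qquad \delta_hf(t):=f(t+h)-f(t).
\]
We write $\hat f(\omega)=(2\pi)^{-1/2}\int e^{i\omega t}f\,dt$, so that $D=i\partial_t$ has symbol $\omega$. Recall that indicators of half-lines, and hence bounded functions of bounded variation, are multipliers on $\dot H^{\pm1/4}(\R)$.

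\begin{lemma}[Radial Sobolev embedding]\label{sob} Let $f\in L^2(\R^d)$ be radial with $\|f\|_{\dot B^s_{2,\infty}}\lesssim1$. Then
\begin{gather*}
\|f\|_{L^2(|x|\leq R)}\lesssim R^s,\qquad \|\nabla f\|_{L^2(|x|\leq R)}\lesssim R^{s-1},\qquad |x|^2|f(x)|^\alpha\lesssim1,\\
\|\nabla f\|_{L^2(R\leq|x|\leq2R)}\lesssim\|f\|_{L^2(R/2\leq|x|\leq4R)}^{1-1/s}.
\end{gather*}
If $N^s\|P_Nf\|_{L^2}\to0$ as $N\to\infty$, then $\|f\|_{L^2(|x|\leq R)}=o(R^s)$ as $R\to0$, and $|x|^2|f(x)|^\alpha\to0$ as $x\to0$.
\end{lemma}

\begin{proof} For the estimates on balls, sum over $N$, using Bernstein's inequality when $N\leq1/R$. The pointwise bounds then follow from the one-dimensional Sobolev inequality on $[R,2R]$. The estimate on annuli follows by interpolation, since rescaled bump functions act uniformly boundedly on $\dot B^s_{2,\infty}$ for $0<s<\frac d2$.
\end{proof}

\subsection{Local theory and a continuation criterion}
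The $H^2$ theory quoted above is due to Kato \cite{Kato}; see also \cite[Section~4.8]{Caz}. It includes the fact that $\|u(t)\|_{H^2}\to\infty$ as $t\to T$ if $T<\infty$. We also need the smoothing estimate of Kato and Yajima \cite{KY}: if $(i\partial_t+\Delta)y=G_1+G_2$ on an interval containing $t_0$, then
\begin{equation}\label{kato}
\|y\|_{L_t^\infty L_x^2}+\||x|^{-1}y\|_{L^2_{t,x}}\lesssim\|y(t_0)\|_{L^2}+\||x|G_1\|_{L^2_{t,x}}+\|G_2\|_{L^1_tL^2_x}.
\end{equation}

Because $\alpha$ is small, we measure regularity by differences in time, as in \cite{Kato, Pecher}. Assume \eqref{bound} from now on. Split the nonlinearity at $|x|=A\sqrt h$ and apply Lemma~\ref{sob} and \eqref{kato}. This gives
\begin{equation}\label{duh}
\|u(t+h)-e^{ih\Delta}u(t)\|_{L^2}\lesssim A^{s-2}h^{s/2}+\bigl\||x||u|^{1+\alpha}\bigr\|_{L^2([t,t+h]\times\{|x|\leq A\sqrt h\})},
\end{equation}
and the last term is $O(A^{s-1}h^{s/2})$. As $s<2$, we deduce
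\begin{equation}\label{holder}
\|\delta_hu(t)\|_{L^2}\lesssim h^{s/2}.
\end{equation}
Thus $u$ extends to an element of $C([0,T];H^1)$, and we set $u^*=u(T)$.

\begin{lemma}[Continuation criterion]\label{criterion} Let $\eta>0$ be sufficiently small and $r_0>0$. If $|x|^2|u(t,x)|^\alpha\leq\eta$ for all $|x|\leq r_0$ and all $t$ close to $T$, then $u$ stays bounded in $H^2$ as $t\to T$.
\end{lemma}

\begin{proof} Near $T$ we have $|u|^\alpha\leq\eta|x|^{-2}+C$. Apply \eqref{kato} to $\delta_hu$, starting from a fixed time $t_0$ close to $T$. Absorbing the right-hand side gives $\|\delta_hu(t)\|_{L^2}\lesssim\|\delta_hu(t_0)\|_{L^2}\lesssim h$, so $u_t$ is bounded in $L^2$. The equation then gives $\|\Delta u\|_{L^2}\leq C+\eta\||x|^{-2}u\|_{L^2}$, and we conclude by Rellich's inequality.
\end{proof}

\subsection{The radial Helmholtz equation}
Let $\mu=\frac d2-1$ and $c=\mu^2-\frac14$. The function $v=r^{\frac{d-1}2}u$ solves
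\[
iv_t+v_{rr}=cr^{-2}v-|u|^\alpha v,
\]
and by Lemma~\ref{sob} and \eqref{holder},
\begin{equation}\label{crude}
|v|\lesssim r^{s-\frac12},\qquad\int_0^R|v_r|^2\,dr\lesssim R^{2s-2},\qquad\|\delta_hv(t)\|_{L^2_r}\lesssim h^{s/2}.
\end{equation}
After a cutoff and a Fourier transform in time, we will meet the equation
\begin{equation}\label{ode}
W''+(\omega-cr^{-2})W=G,\qquad\omega\in\R\setminus\{0\}.
\end{equation}
Let $\kappa=\sqrt\omega$ for $\omega>0$ and $\kappa=i\sqrt{|\omega|}$ for $\omega<0$. Define
\[
L_+=\partial_r-i\kappa,\qquad L_-=\partial_r+i\bar\kappa,
\]
and use the same symbols for the corresponding operators on functions of $(t,r)$. For $r\leq\rho$,
\begin{equation}\label{transport}
L_+W(r)=e^{i\kappa(\rho-r)}L_+W(\rho)-\int_r^\rho e^{i\kappa(r'-r)}(W''+\omega W)(r')\,dr',
\end{equation}
and the exponentials have modulus at most one. For $\omega>0$ the same identity holds for $L_-$, with $-\kappa$ in place of $\kappa$. For $\omega<0$ we also have
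\begin{equation}\label{evanescent}
W(r)=e^{-|\kappa|r/2}W(r/2)+\int_{r/2}^re^{-|\kappa|(r-r')}L_+W(r')\,dr'.
\end{equation}

In terms of Bessel and Hankel functions, put $J(r)=\sqrt{\pi r/2}\,J_\mu(\kappa r)$ and $H(r)=\sqrt{\pi r/2}\,H^{(1)}_\mu(\kappa r)$. If $W$ solves \eqref{ode} and $r^{-\frac{d-1}2}W\in H^2(\R^d)$, then for $r\leq\rho$,
\begin{equation}\label{green}
W(r)=-i\int_0^\rho J(r_<)H(r_>)G(r')\,dr'+iJ(r)H(\rho)\bigl(W'-\tfrac{H'}HW\bigr)(\rho),
\end{equation}
where $r_<=\min(r,r')$ and $r_>=\max(r,r')$. The standard asymptotics at zero and infinity show that, for $r\leq r'$,
\begin{equation}\label{bessel1}
|H(r')|\lesssim|H(r)|,\qquad|\tfrac{H'}H(r)-i\kappa|\lesssim r^{-1},\qquad|J(r)H(r')|\lesssim r,
\end{equation}
and
\begin{equation}\label{bessel2}
|J(r)H(r')|\lesssim_Lr(r/\ell)^{\mu-\frac12}\qtq{if}r\leq\ell\leq r'\qtq{and}|\omega|\leq L\ell^{-2}.
\end{equation}
The bounds on $J(r)H(r')$ persist, with constants depending on $L$, if we apply $r\partial_r$ when $|\omega|\leq Lr^{-2}$, and likewise in $r'$.

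\section{Proof of Theorem~\ref{T2}}
In this section we assume, for a contradiction, that $T<\infty$, that \eqref{bound} holds, and that
\begin{equation}\label{regular}
N^s\|P_Nu^*\|_{L^2}\to0\qtq{as}N\to\infty .
\end{equation}
Since $d>4s+4$ means $\mu>2s+1$, we may fix $0<\theta<\frac12$, $0<\beta<\mu$, and $\gamma$ with
\begin{equation}\label{exponents}
\tfrac1{2\beta}<\gamma<\tfrac{\theta}{2(s+\theta)}.
\end{equation}
In particular $\beta>2s+1$ and $\gamma<\frac1{4s+2}$. We let $\sigma>0$ be small depending on these exponents. The small constant $\eta>0$ will be fixed in the proof of Proposition~\ref{flux}.

We first exclude self-similar concentration by conservation of mass, in the spirit of \cite{KM}.

\begin{lemma}[No self-similar concentration]\label{end} As $\lambda\to0$, the functions $\lambda^{2/\alpha}u(T+\lambda^2t,\lambda x)$ tend to zero in $H^1_{\rm loc}(\R^d)$, locally uniformly in $t\leq0$. Moreover,
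\[
\eps(h):=h^{-s/2}\|u(T-h)-u^*\|_{L^2}\to0\qtq{as}h\to0.
\]
\end{lemma}

\begin{proof} By \eqref{bound}, \eqref{holder}, and $s>1$, these functions form a precompact family. Let $U$ be a limit. Then $U(0)=0$ by \eqref{regular} and Lemma~\ref{sob}. Hence $\|U(t)\|_{L^2}\lesssim|t|^{s/2}$ by \eqref{holder}, and $U$ is locally bounded in time with values in $H^1$. The identity $\partial_t|U|^2=-2\nabla\cdot\Im(\bar U\nabla U)$ passes to the limit. Thus $U$ conserves mass, and $U=0$.

It follows by dominated convergence that, for $t=T-h$ and fixed $A$, the last term of \eqref{duh} is $o(h^{s/2})$. By \eqref{regular}, also $\|(e^{-ih\Delta}-1)u^*\|_{L^2}=o(h^{s/2})$. Now let $A\to\infty$.
\end{proof}

\begin{lemma}[The outermost bubble]\label{select} There exist $t_n\to T$ and $\lambda_n\to0$ with $t_n-n\lambda_n^2\geq T/2$ and $T_n:=\lambda_n^{-2}(T-t_n)\geq n$ such that the solutions $u_n(t,x)=\lambda_n^{2/\alpha}u(t_n+\lambda_n^2t,\lambda_nx)$ satisfy $|u_n(0,1)|^\alpha\geq\eta$ and
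\begin{equation}\label{small}
r^2|u_n(t,r)|^\alpha\leq\eta\qtq{for}-n<t<T_n,\quad2\leq r\leq\sqrt{n+T_n}.
\end{equation}
\end{lemma}

\begin{proof} Choose $r_0$ so that $r^2|u^*|^\alpha\leq\eta/2$ for $r\leq r_0$. Call $(t,r)$ \emph{active} if $r\leq r_0$ and $r^2|u(t,r)|^\alpha\geq\eta$. By Lemma~\ref{criterion} there are active points with $t\to T$. Along any such sequence $r\to0$, because $u(t)\to u^*$ locally uniformly in $r>0$. Then Lemma~\ref{end} gives
\begin{equation}\label{slow}
(T-t)/r^2\to\infty .
\end{equation}

For large $j$, let $a_j$ be the last time at which some $r\geq2^{-j}$ is active. Then $a_j<T$ and $a_j\nearrow T$. Fix $n$. If $a_j-a_{j-1}\leq n4^{1-j}$ for all large $j$, then $T-a_j\lesssim n4^{-j}$, contradicting \eqref{slow}. So $a_j-a_{j-1}>n4^{1-j}$ for arbitrarily large $j$. For a large enough such $j$, take $t_n=a_j$, and let $\lambda_n\in[2^{-j},2^{1-j})$ be a radius active at that time.
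\end{proof}

From now on $u$ and $v$ denote the rescaled functions, and all constants are independent of $n$. Define the local mass and energy
\[
m(t,R)=\int_0^R|v|^2\,dr,\qquad e(t,R)=\int_0^R\bigl(\tfrac12|u_r|^2-\tfrac1{\alpha+2}|u|^{\alpha+2}\bigr)r^{d-1}\,dr.
\]
A \emph{window} is an interval $I=[t_0-\tau,t_0+\tau]$ with $\tau$ large and $[t_0-10\tau,t_0+10\tau]\subset(-n,T_n)$. A \emph{bump} on $I$ is a function $\varphi\in C_c^\infty(I)$ with $0\leq\varphi\leq1$ and $|\varphi^{(j)}|\lesssim\tau^{-j}$ for $j\leq2$. We always write $w=\varphi v$.

In the next proposition, $\Theta^2$ measures the mass radiated during a window. The first estimate says that it is paid for by a loss of local mass. The last says that low frequencies carry away little energy.

\begin{proposition}[Flux estimates]\label{flux} Let $\eta$ be sufficiently small. For each $n$ there are distributions $f_h$ on $\R$, for $0<h\leq1$, with
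\begin{equation}\label{fh}
\|f_h\|_{\dot H^{-1/4}}\lesssim\eps(\lambda_n^2h)h^{s/2}
\end{equation}
and the following property. For every window and bump there exist $R\in[\tau^\gamma,2\tau^\gamma]$ and $\Theta\geq\tau^{-\sigma}$ such that
\begin{gather}
\Theta^2\leq\int\varphi\varphi'\,m(t,R)\,dt+C\tau^{-2\sigma},\label{F1}\\
r^{-\frac12}\|w(r)\|\lesssim\Theta+\tau^{\frac12}r^{-\beta}\qtq{for}2\leq r\lesssim R,\label{F2}\\
\Bigl|\Im\int_{-\infty}^{t_1}\bar ww_r(t,R)\,dt\Bigr|\lesssim\Theta^2\qtq{for all}t_1.\label{F3}
\end{gather}
Moreover, for every $0<\nu<1$, with $N$ ranging over dyadic numbers,
\begin{equation}\label{F4}
\Bigl|\int\varphi\varphi'\,e(t,R)\,dt\Bigr|\lesssim\nu\Theta^2+C_\nu\Bigl(\tau^{-\sigma}+\sum_{N\geq1}N\|\varphi f_{1/N}\|_{H^{-1/4}}^2\Bigr).
\end{equation}
\end{proposition}

We deduce the theorem before proving the proposition.

\begin{proof}[Proof of Theorem~\ref{T2}] By Cauchy--Schwarz in time, \eqref{crude}, and \eqref{F2},
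\begin{equation}\label{tail}
\int|\varphi\varphi'|\int_A^{CR}|v|^2\,dr\,dt\lesssim A^{s+1-\beta}+\tau^{-\sigma}\Theta\qtq{for}2\leq A\leq CR.
\end{equation}
When $A\sim R$, the right-hand side is $O(\tau^{-\sigma}\Theta)$. If $\Theta\lesssim1$, then \eqref{F2}, the annulus estimate in Lemma~\ref{sob}, and H\"older's inequality also give
\begin{equation}\label{annulus}
\int|\varphi\varphi'|\int_{|x|\sim R}|\nabla u|^2+R^{-2}|u|^2+|u|^{\alpha+2}\,dx\,dt\lesssim(R^2/\tau)^{1-\frac1s}\lesssim\tau^{-\sigma}.
\end{equation}
Here we used $\varphi\leq\varphi^{2(1-1/s)}$.

Fix a large $\tau_0$ and take $n\gg\tau_0$. A Whitney decomposition provides boundedly overlapping windows $I_k$, $k\geq0$, with $\tau_k\sim\min(|t|+\tau_0,T_n-t)\gtrsim\tau_0$ on $I_k$. We choose bumps $\varphi_k$ on them so that:
\begin{itemize}
\item $\Phi=\sum_k\varphi_k^2$ equals $1$ on $[0,T_n-100\tau_0]$;
\item $\varphi_0$ increases from $0$ to $1$ on $[-\tau_0,0]$, and the other bumps vanish for $t\leq0$.
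\end{itemize}
Note that $\sum_k\tau_k^{-\sigma}\lesssim\tau_0^{-\sigma}$. Let $R_k$ and $\Theta_k$ be given by Proposition~\ref{flux}. Put $\psi=\Phi'1_{t\leq0}$, which is a probability density, and
\[
\bar m=\int\psi\,m(t,R_0)\,dt,\qquad\bar e=\int\psi\,e(t,R_0)\,dt.
\]
Below, $o(1)$ refers to the limit $n\to\infty$ with all other parameters fixed.

\emph{Mass.} Choose $R(t)$ comparable to $R_k$ on each $I_k$, with $R(t)=R_0$ for $t\leq0$. By \eqref{tail}, replacing $R_k$ by $R(t)$ in \eqref{F1} costs $O(\tau_k^{-\sigma}\Theta_k)$. The main terms then sum to $\frac12\int\Phi'm(t,R(t))\,dt$. The part of this integral near $T_n$ is $o(1)$ by Lemma~\ref{end}. Hence
\begin{equation}\label{budget}
\sum_k\Theta_k^2\lesssim\bar m+\tau_0^{-2\sigma}+o(1).
\end{equation}
By \eqref{crude} and \eqref{tail} with $A=2$, we have $\bar m\lesssim1+\tau_0^{-\sigma}\Theta_0$. Thus $\sum_k\Theta_k^2\lesssim1$ for large $n$, uniformly in $\tau_0$.

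\emph{Energy.} The map $(g_k)\mapsto\sum\varphi_kg_k$ is bounded from $\ell^2H^j$ to $H^j$ for $j=0,1$. By interpolation and duality, $\sum_k\|\varphi_kf\|_{H^{-1/4}}^2\lesssim\|f\|_{H^{-1/4}}^2$. So by \eqref{fh}, Lemma~\ref{end}, and $s>1$,
\[
\sum_k\sum_{N\geq1}N\|\varphi_kf_{1/N}\|^2_{H^{-1/4}}\lesssim\sum_{N\geq1}N^{1-s}\eps(\lambda_n^2/N)^2=o(1).
\]
We now sum \eqref{F4} as we summed \eqref{F1}, using \eqref{annulus} to change the radii. We obtain
\begin{equation}\label{energy}
|\bar e|\lesssim\nu+C_\nu\tau_0^{-\sigma}+o(1).
\end{equation}

\emph{Virial.} Let $\chi$ be a smooth radial cutoff, equal to $1$ on $|x|\leq R_0$ and to $0$ on $|x|\geq2R_0$. Set $V(t)=\Im\int\chi\bar u\,x\cdot\nabla u\,dx$, so that $|V|\lesssim R_0^{2s}$. Up to terms on the annulus of the kind appearing in \eqref{annulus}, the virial identity reads
\[
V'(t)=\int_{|x|\leq R_0}2|\nabla u|^2-\tfrac{d\alpha}{\alpha+2}|u|^{\alpha+2}\,dx=d\alpha|S^{d-1}|\,e(t,R_0)-\alpha s\int_{|x|\leq R_0}|\nabla u|^2\,dx.
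\]
Integrate against $\psi$, noting that $|\int\psi V'\,dt|\lesssim R_0^{2s}/\tau_0\lesssim\tau_0^{-\sigma}$. This gives
\[
\int\psi\|\nabla(\chi u)\|_{L^2}^2\,dt\lesssim|\bar e|+\tau_0^{-\sigma}.
\]
Using Hardy's inequality for $r\leq A$ and \eqref{tail} for $r\geq A$, we find
\[
\bar m\lesssim A^2(|\bar e|+\tau_0^{-\sigma})+A^{s+1-\beta}.
\]

Choose $A$ large, then $\nu$ small, then $\tau_0$ large, and finally $n$ large. By \eqref{energy}, this makes $\bar m$ as small as we like. By \eqref{budget}, the same is true of $\Theta_0$. Since $\partial_tm=-2\Im(\bar vv_r)$, estimate \eqref{F3} with $w=\varphi_0v$ gives
\[
m(0,R_0)=\bar m-2\Im\int_{-\infty}^0\bar ww_r(t,R_0)\,dt\lesssim\bar m+\Theta_0^2 .
\]
But $|u(0,1)|^\alpha\geq\eta$ and \eqref{crude} imply $m(0,2)\gtrsim_\eta1$. This is a contradiction.
\end{proof}

To prove Proposition~\ref{flux}, we integrate \eqref{ode} inward from $r\sim\sqrt\tau$. The next lemma supplies the boundary conditions there: little comes in, and what goes out is determined by the solution at the blowup time.

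Let $v^h$ solve $iv^h_t+v^h_{rr}=0$ on the line, with $v^h(T_n-h)$ equal to the odd extension of $\delta_hv(T_n-h)$. Define $f_h=\partial_rv^h(\cdot,0)$. Then \eqref{fh} follows from Plancherel's theorem and the change of variables $\omega=\xi^2$.

\begin{lemma}[Radiation conditions]\label{radiation} Let $0<h\leq\tau$. The following bounds hold in mean square over $\rho\in[\sqrt\tau,2\sqrt\tau]$:
\begin{gather*}
\rho^{-1}\|w(\rho)\|+\|L_+w(\rho)\|\lesssim\tau^{\frac s2-\frac14},\\
\rho^{-1}\|\delta_hw(\rho)\|+\|L_+\delta_hw(\rho)\|+\|L_-(\delta_hw-\varphi v^h)(\rho)\|\lesssim\tau^{-\frac14}h^{\frac s2}.
\end{gather*}
\end{lemma}

\begin{proof} By \eqref{crude}, we have in mean square
\[
\rho^{-1}\|w\|+\|w_r\|\lesssim\tau^{\frac s2-\frac14}\qtq{and}\|\delta_hw\|\lesssim\tau^{\frac14}h^{\frac s2}.
\]
As $s>1$, the formula $\||D|^{1/2}w\|^2=C\int_0^\infty\|\delta_hw\|^2h^{-2}\,dh$ now gives $\|L_\pm w\|\lesssim\tau^{\frac s2-\frac14}$. Next, write $\delta_hw=\varphi\,\delta_hv+(\delta_h\varphi)v(\cdot+h)$. The argument just given applies to the second term and gains a factor $h/\tau\leq(h/\tau)^{s/2}$. It remains to bound $L_+(\varphi\,\delta_hv)$ and $L_-(\varphi(\delta_hv-v^h))$.

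These bounds are scale invariant, so we return to the original variables, in which $I\subset[T/2,T]$. Extend $v$ by zero to $t<0$ and let $y=\delta_hv$. Then $iy_t+y_{rr}=g+g_0$, where
\[
\|r^2g(t)\|_{L^2_r}\lesssim h^{s/2},\qquad g_0=1_{[-h,0]}(t)\bigl[(cr^{-2}-|u|^\alpha)v\bigr](t+h)+i\bigl(\boldsymbol\delta(t+h)-\boldsymbol\delta(t)\bigr)v(0),
\]
and $\boldsymbol\delta$ is the Dirac mass. The multipliers $\kappa(D)$ and $e^{i\kappa(D)x}$, $x>0$, have kernels supported in $t\geq0$. For $t>0$ these kernels are constant multiples of
\[
t^{-\frac32}\qtq{and}K(t,x)=xt^{-\frac32}e^{ix^2/4t},
\]
respectively. Cut $y$ off smoothly after time $t_0+2\tau$, apply \eqref{transport}, and restrict to $I$. The boundary term tends to zero in distributions as the outer radius tends to infinity, because $\hat y(\omega,\cdot)\in H^2(1,\infty)$. Hence, on $I$,
\[
L_+y(\rho)=-\int_\rho^\infty e^{i\kappa(D)(r-\rho)}(g+g_0)(r)\,dr.
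\]

We estimate the right-hand side in three parts.
\begin{itemize}
\item Where $|t-t_0|\leq4r^2$, use that $e^{i\kappa(D)x}$ is a contraction on $L^2_t$. The region $r\sim\ell$ contributes $O(\ell^{-1/2}h^{s/2})$, and we sum over dyadic $\ell\gtrsim\sqrt\tau$.
\item Where $t_0-t>4r^2$, use the size of $K$. The contribution is pointwise at most
\[
C\int_{t_0-t>4\tau}(t_0-t)^{-\frac32}\int_{\sqrt\tau}^\infty r|g|\,dr\,dt\lesssim\tau^{-\frac34}h^{\frac s2}.
\]
\item The source $g_0$ lies at distance at least $T/2$ from $I$. Both $\int r^{-1}|v(t)|\,dr$ and $\int(1+r)^3|v(0)|\,dr$ are bounded, the latter because $|x|^4u_0\in L^2$. So $g_0$ contributes $O(h)$ pointwise.
\end{itemize}
Since $h\leq\tau\leq T$, we conclude that $\|\varphi L_+y(\rho)\|\lesssim\tau^{-1/4}h^{s/2}$.

The kernel of $[\kappa(D),\varphi]$ is $O(|\varphi(t)-\varphi(t')||t-t'|^{-3/2})$ and is supported in $t'\leq t$. Therefore
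\[
\|[\kappa(D),\varphi]y(\rho)\|\lesssim\tau^{-\frac12}\|y(\rho)\|_{L^2(|t-t_0|\leq2\tau)}+\tau^{\frac12}\int_{t_0-t>2\tau}(t_0-t)^{-\frac32}|y(t,\rho)|\,dt.
\]
By \eqref{crude} this is $O(\tau^{-1/4}h^{s/2})$ in mean square; for $-h\leq t\leq0$ we use the pointwise bound on $v$. This proves the estimate for $L_+$.

For $L_-$, apply the same argument backward in time to $\delta_hv-v^h$. This function vanishes at time $T-h$, so there is no term $g_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flux}] Define
\[
Y(r)=r^{-\frac12}\|w(r)\|,\qquad Y_h(r)=r^{-\frac12}\|\delta_hw(r)\|\leq2Y(r),\qquad b(r)=r^s(r/\sqrt\tau)^\theta.
\]
The function $\hat w$ solves \eqref{ode} with source $\hat G$, where $G=-|u|^\alpha w+i\varphi'v$. By \eqref{crude} and \eqref{small}, for $2\leq r\leq2\sqrt\tau$ and $h\leq\tau$,
\begin{equation}\label{source}
r^{\frac32}\|G(r)\|\lesssim\eta Y(r)+b(r),\qquad\|\delta_hG(r)\|\lesssim\eta r^{-2}\|\delta_hw(r)\|+q_h(r),
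\end{equation}
where $q_h(r)=h\tau^{-\frac12}r^{s-\frac52}+\tau^{-1}\|\delta_hv(r)\|_{L^2(I)}$. For $r\geq\sqrt\tau$ no smallness is needed here, since then $Y\lesssim b$ and $r^{-2}\|\delta_hw\|\lesssim q_h$. Moreover,
\begin{equation}\label{qh}
\int_{\sqrt h}^{2\sqrt\tau}q_h(r)\,dr\lesssim\tau^{-\frac14}h^{\frac s2}.
\end{equation}
Whenever we use \eqref{transport} or \eqref{green}, we average over $\rho\in[\sqrt\tau,2\sqrt\tau]$ and bound the boundary terms by Lemma~\ref{radiation}.

\medskip
\emph{Step 1. Time differences in an exterior region.} Let $2\leq\ell\leq\sqrt\tau$ and $h\leq\ell^2$. Apply \eqref{green} to $\delta_hw$. For $r\geq\ell$, the sources in $(0,\ell)$ contribute a multiple of $H(r)$. By \eqref{bessel1}, this is controlled by its value at $\ell$, which we recover from \eqref{green} at $r=\ell$. Thus, for $\ell\leq r\leq\sqrt\tau$,
\[
\|\delta_hw(r)\|\lesssim\|\delta_hw(\ell)\|+\eta\int_\ell^{\sqrt\tau}\frac{\min(r,r')}{r'^2}\|\delta_hw(r')\|\,dr'+r\tau^{-\frac14}h^{\frac s2}.
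\]
For $0<p<1$, the integral operator maps $r^p$ to $O_p(r^p)$. Taking $p=\frac12$ and $p=\frac12+\theta$, we can absorb it when $\eta$ is small:
\begin{equation}\label{ext}
Y_h(r)\lesssim Y_h(\ell)+h^{\frac s2}(r/\sqrt\tau)^\theta.
\end{equation}
Insert this into \eqref{source} and \eqref{transport}, and use $\theta<\frac12$. We get
\begin{align}
\ell^{\frac12}\int_\ell^{2\sqrt\tau}\|\delta_hG\|\,dr&\lesssim\eta Y_h(\ell)+h^{\frac s2}(\ell/\sqrt\tau)^\theta,\label{ext1}\\
\ell^{\frac12}\int_\ell^{2\sqrt\tau}r^{-2}\|\delta_hw\|\,dr+\ell^{\frac12}\|L_+\delta_hw(\ell)\|&\lesssim Y_h(\ell)+h^{\frac s2}(\ell/\sqrt\tau)^\theta.\label{ext2}
\end{align}
For $|\omega|\geq\ell^{-2}$, any $f$ satisfies
\begin{equation}\label{avg}
|\hat f(\omega)|\lesssim\ell^{-2}\int_0^{\ell^2}|\widehat{\delta_hf}(\omega)|\,dh.
\end{equation}
So \eqref{ext2} implies
\begin{equation}\label{somm}
r^{\frac12}\|1_{|D|\geq r^{-2}}L_+w(r)\|\lesssim Y(r)+b(r)\qtq{for}2\leq r\leq\sqrt\tau.
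\end{equation}

\medskip
\emph{Step 2. The mass flux.} By \eqref{crude}, we may choose $R\in[\tau^\gamma,2\tau^\gamma]$ so that $\|v_r(R)\|_{L^2(I)}\lesssim\tau^{1/2}R^{s-3/2}$. We may also assume that $v_t(\cdot,R)\in L^2(I)$ and $\partial_te(t,R)=R^{d-1}\Re(\bar u_tu_r)$, as these hold for almost every radius. By \eqref{exponents},
\[
\tau^{\frac12}R^{-\beta}+b(R)\lesssim\tau^{-\sigma}.
\]
Define
\begin{gather*}
F(r)=\Im\int\bar ww_r\,dt=\int\varphi\varphi'm(t,r)\,dt,\qquad\Theta^2=\max(F(R),0)+\tau^{-2\sigma},\\
Z(r)=\Theta+\tau^{\frac12}r^{-\beta}+b(r),\qquad X=1+\sup_{2\leq r\leq\sqrt\tau}Y(r)/Z(r)<\infty.
\end{gather*}
We claim that $X\lesssim1$. For $r\leq4$, \eqref{crude} gives $Y\lesssim\tau^{1/2}\lesssim Z$. So let $4\leq r\leq\sqrt\tau$. Fix a large $L\geq16$, and let $\Pi=1_{|D|\leq Lr^{-2}}$.

Divide the frequencies of $\Pi$ into the following blocks:
\begin{itemize}
\item $r^{-2}\leq|\omega|\leq Lr^{-2}$, to which we attach the radius $\ell=r$;
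\item $\ell^{-2}\leq|\omega|<4\ell^{-2}$, for $\ell=2r,4r,\dots$ up to $\sqrt\tau$;
\item the remaining frequencies, which satisfy $|\omega|\leq4/\tau$, with $\ell=\rho$.
\end{itemize}
On each block apply \eqref{green} and \eqref{bessel2}. We estimate the sources in $r'\leq\ell$ for all blocks at once, by Minkowski's inequality. For the sources in $r'\geq\ell$ and the boundary term, we use \eqref{avg}, \eqref{ext1}, and Lemma~\ref{radiation}. This yields
\begin{align*}
r^{-\frac12}\|\Pi w(r)\|+r^{\frac12}\|\Pi w_r(r)\|&\lesssim_L\int_0^{2\sqrt\tau}\Bigl(\frac{r_<}{r_>}\Bigr)^\mu r'^{\frac32}\|G(r')\|\,\frac{dr'}{r'}\\
&\quad+\sum_{\ell\leq\sqrt\tau}\Bigl(\frac r\ell\Bigr)^\mu\bigl(\eta Y(\ell)+b(\ell)\bigr)+\Bigl(\frac r{\sqrt\tau}\Bigr)^\mu\tau^{\frac s2}.
\end{align*}
The range $r'\leq2$ contributes $O(\tau^{1/2}r^{-\mu})$. Since $s+\theta<\beta<\mu$, \eqref{source} now gives
\begin{equation}\label{low}
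r^{-\frac12}\|\Pi w(r)\|+r^{\frac12}\|\Pi w_r(r)\|\leq C_L(\eta X+1)Z(r).
\end{equation}

For the remaining frequencies we use conservation of mass. By \eqref{crude} and $\tau^{-1/2}r^{s+1}\leq b(r)$,
\[
|F(r)-F(R)|\lesssim\Bigl|\int_R^rY(r')b(r')\,\frac{dr'}{r'}\Bigr|\lesssim XZ(r)^2 .
\]
Hence $F(r)\leq CXZ(r)^2$. Now
\[
\Im(\bar{\hat w}\hat w_r)=(\Re\kappa)|\hat w|^2+\Im(\bar{\hat w}L_+\hat w).
\]
Together with \eqref{somm} and \eqref{low}, this controls the frequencies $\omega>Lr^{-2}$. For $\omega<-Lr^{-2}$ we use \eqref{evanescent}, \eqref{somm}, and $|\kappa|^{1/2}e^{-|\kappa|x}\lesssim x^{-1/2}$. Altogether,
\begin{equation}\label{high}
\||D|^{\frac14}(1-\Pi)w(r)\|\leq\bigl(CX+C_L(\eta X+1)\bigr)Z(r),
\end{equation}
with $C$ independent of $L$. Combining \eqref{low} and \eqref{high}, we obtain
\[
X\leq CL^{-\frac14}X+C_L(\eta X+1).
\]
Choosing $L$ large and then $\eta$ small proves the claim, and hence \eqref{F2}.

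At $r=R$, the estimates \eqref{somm}, \eqref{low}, and \eqref{high} now give
\begin{equation}\label{atR}
R^{-\frac12}\|w(R)\|+\||D|^{\frac14}w(R)\|+R^{\frac12}\|L_+w(R)\|\lesssim\Theta.
\end{equation}
Write $w_r=i\kappa(D)w+L_+w$. As $1_{t<t_1}$ is a multiplier on $\dot H^{1/4}$, we deduce \eqref{F3}. In particular $|F(R)|\lesssim\Theta^2$. If $F(R)<0$, this says $|F(R)|\lesssim\tau^{-2\sigma}$. So \eqref{F1} holds for either sign of $F(R)$.

\medskip
\emph{Step 3. High frequencies.} Let $h\leq1$ and $\omega>0$. Apply the version of \eqref{transport} for $L_-$ twice: to $\delta_hw$ on $[r,\rho]$, and to $\varphi v^h$ on $[0,\rho]$. In the second case we use $v^h(t,0)=0$ and $\int_0^\rho\|\varphi'v^h\|\,dr\lesssim\tau^{-1/4}h^{s/2}$. Lemma~\ref{radiation} matches the two at $\rho$. Since $2i\kappa=L_--L_+$, the bounds \eqref{ext1} and \eqref{ext2} give
\begin{equation}\label{out}
|\kappa\,\widehat{\delta_hw}(\omega,r)|\leq|\widehat{\varphi f_h}(\omega)|+z(\omega),\qquad\|z\|_{L^2_\omega}\lesssim r^{-\frac12}\bigl(Y_h(r)+h^{\frac s2}\bigr),
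\end{equation}
for $2\leq r\leq\sqrt\tau$.

We claim that
\begin{equation}\label{Yh}
Y_h(r)\lesssim Z_h(r):=h^{\frac s2}(1+\tau^{\frac12}r^{-\beta})\qtq{for}3\leq r\leq\sqrt\tau.
\end{equation}
By \eqref{crude}, $Y_h(\ell)\lesssim\tau^{1/2}h^{s/2}$ for some $\ell\in[2,3]$. So \eqref{ext} gives the claim for $r\leq6$. Let $X_h=1+\sup Y_h/Z_h$ over $[3,\sqrt\tau]$, and take $r\geq6$.

Apply \eqref{green} to $\Pi\delta_hw$. By \eqref{crude} and \eqref{bessel2}, the sources in $r'\leq3$ contribute $O_L(\tau^{1/2}h^{s/2}r^{1/2-\mu})$. For $3\leq r'\leq r$ use \eqref{bessel2}, \eqref{source}, and \eqref{qh}. For $r'\geq r$ use \eqref{bessel1} and \eqref{ext1}. We find
\[
r^{-\frac12}\|\Pi\delta_hw(r)\|\leq C_L(\eta X_h+1)Z_h(r).
\]
For $\omega>Lr^{-2}$ use \eqref{out} and $\|\varphi f_h\|_{\dot H^{-1/4}}\lesssim h^{s/2}$. For $\omega<-Lr^{-2}$ use \eqref{evanescent} and \eqref{ext2}. These give
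\[
r^{-\frac12}\|(1-\Pi)\delta_hw(r)\|\leq CL^{-\frac14}X_hZ_h(r).
\]
As in Step 2, \eqref{Yh} follows for $L$ large and $\eta$ small. This fixes $\eta$.

\medskip
\emph{Step 4. The energy flux.} The local energy identity at $r=R$ gives
\[
2\int\varphi\varphi'e(t,R)\,dt=-\Re\int\bar w_tw_r\,dt+\int\varphi\varphi'\bigl(\Re\bar vv_r-\tfrac{d-1}{2R}|v|^2\bigr)\,dt.
\]
By \eqref{atR} and the choice of $R$, the last integral is $O(\Theta\tau^{-1/2}R^{s-1})$, which is acceptable for \eqref{F4}. It remains to bound $\int|\omega||\hat w||\hat w_r|\,d\omega$ at $r=R$.

By \eqref{atR}, the range $|\omega|\leq\nu$ contributes $O(\nu\Theta^2)$.

Next let $N\geq1$ be dyadic, $h=1/N$, and $\Omega=\{N\leq|\omega|\leq2N\}$. On $\Omega$ the symbol of $\delta_h$ is bounded below. By \eqref{Yh}, $Y_h\lesssim h^{s/2}$ on $[R/2,R]$. So \eqref{out}, \eqref{evanescent}, and \eqref{ext2} yield
\[
\|\kappa\hat w(R)\|_{L^2(\Omega)}+\|\hat w_r(R)\|_{L^2(\Omega)}\lesssim N^{\frac14}\|\varphi f_{1/N}\|_{H^{-1/4}}+R^{-\frac12}N^{-\frac s2}.
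\]
Hence
\[
\int_\Omega|\omega||\hat w||\hat w_r|\,d\omega\lesssim N\|\varphi f_{1/N}\|^2_{H^{-1/4}}+R^{-1}N^{\frac12-s}.
\]
The range $\nu\leq|\omega|\leq1$ is treated in the same way with $h=1$, at the cost of a constant depending on $\nu$. Summing over $N$ proves \eqref{F4}.
\end{proof}

\end{document}
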